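\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Hs}{\mathscr H}
\newcommand{\V}{\mathcal V}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\begin{document}

\title[The boundary of the Hitchin component]{Higgs Bundles, Shear Coordinates, and the Boundary of the Hitchin Component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
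We extend Wolf's harmonic maps description of the Thurston compactification to the $\PGL(r,\R)$ Hitchin component of a closed surface, for every $r$. Hitchin's parametrization by holomorphic differentials on a Riemann surface compactifies the component to a closed ball. We show that the points at infinity are exactly the asymptotic classes of Fock--Goncharov shear coordinates. No assumption is made on the spectral curve. It follows that: (1) the ball does not depend on the Riemann surface, so the mapping class group acts on it; (2) every ray of differentials converges in Parreau's compactification, onto which the ball maps continuously; and (3) the Bonahon--Dreyer coordinates give charts at infinity.
\end{abstract}

\maketitle

\section{Introduction}

There are two ways to describe how a sequence leaves the Hitchin component of a closed surface. The analytic way starts from a Riemann surface $X$. The self-duality equations identify the component with a vector space of holomorphic differentials on $X$, and adding a point for each ray produces a closed ball. The synthetic way records the growth of geometric quantities, such as eigenvalues or shear coordinates. The first compactification has a simple topology but seems to depend on $X$. The second is natural for the mapping class group, but its topology is hard to see. For Teichm\"uller space, Wolf \cite{Wo} proved that the two agree. We prove that they agree in every rank.

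Our starting point is the work of Ott, Swoboda, Wentworth and Wolf \cite{OSWW} on $\SL(2,\C)$. They show that the shear of an equivariant pleated surface is asymptotic to periods of the spectral curve. They deduce that a partial compactification of the character variety is locally independent of $X$, and they give a condition on the bending which prevents the limiting tree from being folded. These results concern rank two and smooth spectral curves.

Hitchin representations are the higher rank analogue of representations without bending. One therefore expects that their limits are never folded, so that the spectral curve determines their asymptotic geometry. The difficulty is that in higher rank there is no foliation to straighten, and local analysis computes parallel transport only along a restricted class of paths. We replace the foliation by two global structures: positivity of canonical bases, and the hyperk\"ahler metric.

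\subsection{Preliminaries}

\subsubsection{Notation}
Let $\Sigma$ be a closed oriented surface of genus $g\geq2$, with fundamental group $\pi_1$. Fix $r\geq 2$. The Hitchin component $\Hit=\Hit(\Sigma)$ is the component of the $\PGL(r,\R)$ character variety that contains Teichm\"uller space. It has dimension $N=(2g-2)(r^2-1)$, and we lift it to $\SL(2,\R)$ when $r=2$ and to $\SL(r,\R)$ in general. For a matrix $M$, let $L(M)\in\R^r$ list the logarithms of the moduli of its eigenvalues in decreasing order.

\subsubsection{The radial compactification}
For a marked Riemann surface structure $X$ on $\Sigma$, put
\[
B(X)=\bigoplus_{k=2}^r H^0(X,K_X^k),\qquad t\cdot a=(t^2a_2,\dots,t^ra_r).
\]
A semisimple representation $\rho:\pi_1\to\SL(r,\C)$ determines a Higgs bundle on $X$. Let $\Hs_X(\rho)\in B(X)$ be the characteristic polynomial of its Higgs field. By Hitchin's theorem \cite{Hi2}, $\Hs_X:\Hit\to B(X)$ is a homeomorphism. We denote its inverse by $\rho_X$. The \textbf{radial compactification} is the closed ball
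\[
\overline{\Hit}{}^X=\Hit\ \cup\ \bigl(B(X)\setminus\{0\}\bigr)/\R_{>0},
\]
in which $\rho_X(t_n\cdot a_n)\to[a]$ whenever $t_n\to\infty$ and $a_n\to a\neq0$.

\subsubsection{Shear coordinates}
A Hitchin representation has an equivariant positive flag curve $F$, defined on $\partial\pi_1$ \cite{La,FG}. By a \textbf{cut} we mean the following data:
\begin{itemize}
\item a finite cover $\Sigma'\to\Sigma$ of genus at least $3$;
\item a pair of pants $P\subset\Sigma'$ with connected complement $S$, and an orientation of each curve of $\partial P$;
\item ideal triangulations of $S$ and $P$, without self-folded triangles, which spiral toward the attracting endpoints of these curves.
\end{itemize}
We denote a cut by $S$. Evaluate $F$ at the vertices of the triangulation of $S$, and take the logarithms of the triple and double ratios of Fock and Goncharov \cite{FG}. This defines the \textbf{shear coordinates} $\sigma^S:\Hit\to\R^{N_S}$. For $r=2$ they are Thurston's shears.

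\subsection{Results}

\subsubsection{Statement of the main theorem}

\begin{mainthm}
Let $r\geq2$, and let $X$ be a Riemann surface structure on $\Sigma$.
\begin{enumerate}
\item[(i)] For every cut $S$ and every $\gamma\in\pi_1$, the limits
\[
\sigma^S_\infty(a)=\lim_{t\to\infty}t^{-1}\sigma^S\bigl(\rho_X(t\cdot a)\bigr),\qquad
L_\infty^\gamma(a)=\lim_{t\to\infty}t^{-1}L\bigl(\rho_X(t\cdot a)(\gamma)\bigr)
\]
exist, locally uniformly in $a\in B(X)$.
\item[(ii)] The maps $\sigma^S_\infty$ separate the points of $B(X)$.
\item[(iii)] For any other Riemann surface structure $Y$, the identity of $\Hit$ extends to a homeomorphism $\overline{\Hit}{}^X\to\overline{\Hit}{}^Y$. In particular, the action of the mapping class group on $\Hit$ extends continuously to this closed ball.
\end{enumerate}
\end{mainthm}

The spectral curve of $a$ may be singular, reducible or nonreduced. The Hitchin components for $\mathrm{PSp}(2k,\R)$, $\mathrm{SO}(k,k+1)$ and $\mathrm G_2$ are closed, scaling invariant subsets of those above, so the theorem applies to them as well.

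\subsubsection{Relation to Parreau's compactification}
Parreau \cite{Pa} compactifies $\Hit$ by the projective limits of the functions $\gamma\mapsto L(\rho(\gamma))$. This is the higher rank version of the Morgan--Shalen compactification, and its ideal points come from actions on affine buildings.

\begin{cor}\label{cor:parreau}
The identity of $\Hit$ extends to a continuous, mapping class group equivariant surjection from the closed ball onto Parreau's compactification. In particular, every ray $t\mapsto\rho_X(t\cdot a)$ converges there.
\end{cor}

We do not claim that this map is injective.

\subsubsection{Charts at infinity}
For a cut with $\Sigma'=\Sigma$, the coordinates of Bonahon and Dreyer identify $\Hit$ with an open polyhedral cone $\mathcal C$; see \S\ref{sec:BD}. The next statement is a higher rank analogue of the Hubbard--Masur theorem.

\begin{cor}\label{cor:chart}
Let $\mathcal U\subset B(X)$ be the open set on which $L^c_\infty$ has distinct entries for each curve $c$ of $\partial P$. On $\mathcal U$, the Bonahon--Dreyer coordinates of $\rho_X(t\cdot a)$, divided by $t$, converge to a homeomorphism $\mathcal U\to\mathcal C$.
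\end{cor}

\subsection{Further comments}

\subsubsection{Discussion of the proof}
There are two implications to establish.

The first is that the limiting shears determine the limiting spectral curve. By the Kempf--Ness theorem, the existence of an equivariant map with prescribed bounds on its speed is expressed by bounds on finitely many regular functions. These are Laurent polynomials in the exponentiated shears, but their leading terms could cancel. Using theta functions and a volume estimate, we show that no such cancellation is needed for the bounds to hold. Cluster coordinates exist only on surfaces with boundary, so we apply this on large cyclic covers from which one pair of pants is removed.

The second is the converse. Harmonic maps of high energy are, to leading order, assembled from finitely many flat pieces. Hence the limiting shears with spectral curve $a$ lie in a polyhedral set, on which they maximize the limiting energy. Now the energy is a K\"ahler potential for a hyperk\"ahler metric, and the holomorphic symplectic form is constant in shear coordinates. This gives a Monge--Amp\`ere inequality on symplectic \emph{two-planes}, and in two dimensions such an inequality forces strict convexity. So each shear takes finitely many values at the maximizers, and connectedness shows that it has a single limit.

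\subsubsection{Relation with other work}
For $r=2$ the Main Theorem is due to Wolf \cite{Wo}. Parts (i) and (iii), and Corollary \ref{cor:parreau}, are counterparts of part (iii) of the Main Theorem and of Corollaries 1.1 and 1.2 in \cite{OSWW}. Also in rank two, Huang and Su \cite{HS} compare the sphere of the Hitchin base with the dual boundary complex of the character variety, up to homotopy.

In higher rank, the asymptotic problem was posed by Katzarkov, Noll, Pandit and Simpson \cite{KNPS}. Transport along noncritical paths was determined by Collier and Li \cite{CL}, Mochizuki \cite{Mo}, and Sagman and Smillie \cite{SS}. Lemmas \ref{lem:speed} and \ref{lem:wkb} are versions of their results, and the last step of Proposition \ref{prop:flat} adapts an argument of \cite{KNPS}. For rays of cubic differentials with $r=3$, the growth along all closed curves was found by Loftin, Tamburelli and Wolf \cite{LTW}; see also Reid \cite{Re}. We know of no earlier result of this kind for general rays when $r\geq3$.

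Tropical boundaries were introduced by Fock and Goncharov \cite{FG} and studied further by Le \cite{Le}. For the problem of compactifying higher Teichm\"uller spaces see \cite{Wi}, and for a closed ball in the case of $\mathrm{PSL}(2,\R)^2$ see \cite{MOT}. Our positivity input comes from \cite{GHKK,GS,Sh,CMMM}. Averaging a K\"ahler potential over tori is familiar from work on the SYZ conjecture \cite{YL}, and the two-dimensional convexity argument is Alexandrov's \cite{Al}.

\subsubsection{Outline of the paper}
Section \ref{sec:background} collects background, and \S\ref{sec:harmonic} contains the estimates on harmonic maps. The two implications are treated in \S\ref{sec:shear} and \S\ref{sec:convex}. The proofs are assembled in \S\ref{sec:proofs}.

\section{Background material}\label{sec:background}

\subsection{The symmetric space}
For $v\in\R^r$ with sum zero, let $\omega_j(v)$ be the sum of its $j$ largest entries. Write $v\preceq v'$ if $\omega_j(v)\leq\omega_j(v')$ for all $j$. Then $|v|\leq|v'|$, with equality only if $v$ is a rearrangement of $v'$. Error terms in a relation $\preceq$ refer to the inequalities between the $\omega_j$.

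All hermitian metrics will have determinant one. The \textbf{vector distance} $\vec d(k,k')$ between two metrics on $\C^r$ is the decreasing vector given by
\[
\omega_j\bigl(\vec d(k,k')\bigr)=\log\max_{0\neq w\in\Lambda^j\C^r}|w|_k/|w|_{k'} .
\]
Its norm $d(k,k')$ is the Riemannian distance. It satisfies the triangle inequality for $\preceq$. For geodesics $k_s$ and $k'_s$,
\begin{equation}\label{eq:convex}
\vec d(k_s,k_s')\preceq(1-s)\,\vec d(k_0,k_0')+s\,\vec d(k_1,k_1').
\end{equation}
This is the monotonicity of the matrix geometric mean, applied to each $\Lambda^j\C^r$.

\subsection{Higgs bundles}
See \cite{Hi1,Si} for this subsection. Let $\rho$ be semisimple, with harmonic metric $h$. We also regard $h$ as an equivariant map from $\widetilde X$ to the space of metrics. The flat connection is $\nabla=d_A+\Psi$, where $d_A$ is unitary and $\Psi^{1,0}$ is the Higgs field. The vector speed of $h$ in the direction $\xi$ is the decreasing list $\Psi(\xi)^\downarrow$ of eigenvalues of $\Psi(\xi)$. The energy is $E(\rho)=\int_X\tr(\Psi\wedge*\Psi)$.

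For $a\in B(X)$, let $\lambda_1,\dots,\lambda_r$ be the roots of $a$. They are locally holomorphic $1$-forms away from the finite set $Z_a$ where generically distinct roots meet. Define
\[
v_a(\xi)=\bigl(2\re\lambda_i(\xi)\bigr)^\downarrow,\qquad
E_\infty(a)=\int_X\bigl(|v_a(\partial_x)|^2+|v_a(\partial_y)|^2\bigr)\,dx\,dy .
\]
The function $v_a$ is continuous on $TX$. It determines $a$, because $\sum_i\lambda_i^k$ is the $(k,0)$ part of $\sum_i(2\re\lambda_i)^k$.

Fix generators $\gamma_i$ of $\pi_1$, and put $|\rho|=1+\inf_k\max_i d(k,\rho(\gamma_i)k)$. Then
\begin{equation}\label{eq:size}
|\rho|^2\asymp 1+E(\rho)\asymp 1+E_\infty(\Hs_X(\rho)),\qquad \sup_X|\Psi|\leq C|\rho| .
\end{equation}
Indeed, Simpson's estimate bounds $\Psi$ by the eigenvalues of the Higgs field, and integrating $\Psi$ bounds $|\rho|$. Coning over a triangulation bounds $E$ by $C|\rho|^2$. Finally, $E_\infty(\Hs_X(\rho))\leq E(\rho)$ by Schur's inequality.

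On the irreducible locus of the complex character variety, a multiple of $E$ is a K\"ahler potential for Hitchin's $L^2$ metric \cite[\S9]{Hi1}. Goldman's holomorphic symplectic form $\Omega(\beta,\beta')=\int\tr(\beta\wedge\beta')$ is bounded in this metric. Hence there is a constant $c>0$ with the following property. On any holomorphic family of irreducible representations with parameters $(w_1,w_2)$, the function $E$ is plurisubharmonic and
\begin{equation}\label{eq:hk}
\kappa\,E_{w_1\bar w_1}+\kappa^{-1}E_{w_2\bar w_2}\geq c\,|\Omega(\partial_{w_1},\partial_{w_2})|\qquad\text{for all }\kappa>0 .
\end{equation}

\subsection{Bonahon--Dreyer coordinates}\label{sec:BD}
Fix a cut, and suppose that $\Sigma'=\Sigma$. The two triangulations and $\partial P$ form a maximal lamination $\Lambda$. The coordinates $\sigma(\rho)$ of \cite{BD} are the logarithms of the triple ratios of its triangles, and of the double ratios of pairs of triangles made adjacent by slithering. Across a fan of leaves with common endpoint $o$, slithering is the unipotent map which fixes $F(o)$ and matches the flags at the other ends of the two outermost leaves. We use two results.

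\begin{itemize}
\item[(B1)] \cite{BD} The map $\sigma$ is a diffeomorphism from $\Hit$ onto a cone $\mathcal C=\{\ell_\alpha>0\}$ in a vector space $\V$ defined over $\Q$. The $3(r-1)$ independent rational linear forms $\ell_\alpha$ are the gaps $L_j-L_{j+1}$ of the curves of $\partial P$. A point of $\V$ consists of shears $\sigma^S$ and $\sigma^P$ which give the same $\ell_\alpha$, and of $r-1$ free gluing parameters for each curve. In particular, $\sigma^S$ is a surjective linear function on $\V$.
\item[(B2)] \cite{BSZ,SZ} The form $\Omega$ has constant coefficients in these coordinates.
\end{itemize}

Complete the $\ell_\alpha$ to a rational basis of $\V^*$, and then replace each $\ell_\alpha$ by $p_\alpha=\log(e^{\ell_\alpha}-1)$. We obtain a diffeomorphism $p:\Hit\to\R^N$. Let $\bar\sigma:\R^N\to\overline{\mathcal C}$ be the piecewise linear map which sets $\ell_\alpha=\max(p_\alpha,0)$ and keeps the other coordinates. If $t_n\to\infty$ and $t_n^{-1}p(\rho_n)\to p$, then $t_n^{-1}\sigma(\rho_n)\to\bar\sigma(p)$.

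Choose a nonseparating simple closed curve in $S$, and let $\Sigma_m\to\Sigma$ be the dual cyclic cover of degree $m$. The pants $P$ lift to $\Sigma_m$. Let $P_0$ be one lift. Its complement $S_m$ is connected, and a choice of triangulation makes it a cut.

\subsection{Semialgebraic sets}
We need the following facts.

\begin{itemize}
\item[(S1)] \cite[\S2.6]{BCR} Let $f$ and $f_0\geq2$ be continuous semialgebraic functions on a closed semialgebraic set, with $f_0$ proper. Then $|f|\leq f_0^{\,C}$ for some $C$.
\item[(S2)] \cite{Ale} Let $\mathcal D\subset\R_{>0}^M$ be semialgebraic. The set of limits of sequences $t_n^{-1}\log z_n$, with $z_n\in\mathcal D$ and $t_n\to\infty$, is a finite union of rational polyhedral cones.
\end{itemize}

The Hitchin homomorphisms form a closed semialgebraic set. The exponentials of the coordinates $\pm\sigma$ and $\pm p$ are continuous semialgebraic functions on it. So (S1) gives
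\begin{equation}\label{eq:growth}
|\sigma(\rho)|+|p(\rho)|\leq C|\rho| .
\end{equation}

\begin{lem}\label{lem:proper}
Let $\gamma,\gamma'\in\pi_1$ not commute. There is $C$ such that, for every Hitchin homomorphism $\rho$ and all metrics $h$ and $k$,
\[
d(h,k)\leq C\Bigl(1+\max_i d(h,\rho(\gamma_i)h)+d(k,\rho(\gamma)k)+d(k,\rho(\gamma')k)\Bigr).
\]
\end{lem}

\begin{proof}
The group $\langle\gamma,\gamma'\rangle$ acts irreducibly on $\C^r$. Indeed, for each of its nontrivial elements, an invariant subspace either contains the attracting line or lies in the repelling hyperplane. Any $r$ distinct lines of the flag curve are independent, and so are any $r$ distinct hyperplanes \cite{La}. So the subspace is $0$ or $\C^r$.

Consider the closed semialgebraic set of complex conjugates of Hitchin homomorphisms, and conjugate so that $h$ is the standard metric. If $\rho$ stays bounded and $k$ diverges with bounded displacements, then a limit of $\rho(\gamma)$ and $\rho(\gamma')$ fixes a point at infinity. This contradicts irreducibility. So the right hand side is a proper function of $(\rho,k)$. Now apply (S1), replacing each distance by the comparable logarithm of an operator norm.
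\end{proof}

\section{High energy harmonic maps}\label{sec:harmonic}

From now on $t_n\to\infty$. A sequence $(\rho_n,t_n)$ of semisimple representations \textbf{has limit $a$} if $t_n^{-1}\cdot\Hs_X(\rho_n)\to a$. By \eqref{eq:size}, some subsequence has a limit whenever $|\rho_n|=O(t_n)$. We write $h_n$ for the harmonic metric and $t_n\Phi_n$ for the Higgs field.

\subsection{Parallel transport}

\begin{lem}\label{lem:speed}
Suppose $(\rho_n,t_n)$ has limit $a$. Then $\Phi_n$ is uniformly bounded, and its covariant derivative is bounded in $L^2$. Moreover, $t_n^{-1}\Psi_n(\xi)^\downarrow\to v_a(\xi)$ uniformly on unit vectors. Hence $t_n^{-2}E(\rho_n)\to E_\infty(a)$, and for each piecewise $C^1$ path $\gamma$ in $\widetilde X$,
\begin{equation}\label{eq:upper}
t_n^{-1}\vec d\bigl(h_n(\gamma(0)),h_n(\gamma(1))\bigr)\preceq\int_\gamma v_a+o(1).
\end{equation}
\end{lem}

\begin{proof}
The bound on $\Phi_n$ is \eqref{eq:size}. The Weitzenb\"ock formula gives
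\[
\Delta|\Phi_n|^2\geq c|\nabla_A\Phi_n|^2+c\,t_n^2\,|[\Phi_n,\Phi_n^*]|^2-C .
\]
Integration yields the $L^2$ bound, and shows that $[\Phi_n,\Phi_n^*]\to0$ in $L^2$. Thus $|\Phi_n|^2$ tends in $L^1$ to the continuous function $\sum|\lambda_i|^2$. Since $\Delta|\Phi_n|^2\geq-C$, the mean value inequality gives $|\Phi_n|^2\leq\sum|\lambda_i|^2+o(1)$ uniformly. So in a unitary basis in which $\Phi_n$ is triangular, it is diagonal up to $o(1)$. The remaining statements follow.
\end{proof}

A $C^1$ path in $X\setminus Z_a$ is \textbf{noncritical} if the roots can be labelled along it so that, for every $j$, either $\lambda_j\equiv\lambda_{j+1}$ or $\re(\lambda_j-\lambda_{j+1})(\dot\gamma)>0$ throughout.

\begin{lem}\label{lem:wkb}
Equality holds in \eqref{eq:upper} for a noncritical path in a coordinate disk.
\end{lem}

\begin{proof}
Fix a small $\delta>0$. By Fubini's theorem, there is a translate $\gamma_n$ of $\gamma$, by at most $\delta$, on which $\int|\nabla_A\Phi_n|^2\leq C\delta^{-2}$. In a $d_A$-parallel unitary frame along $\gamma_n$, flat sections satisfy $\dot s=-t_nM_ns$, where the $M_n$ are hermitian and equicontinuous. Pass to a subsequence so that $\gamma_n\to\gamma'$ and $M_n\to M$ uniformly. The eigenvalues of $M$ are the entries of $v_a(\dot\gamma')$.

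If $\lambda_j\not\equiv\lambda_{j+1}$, the top eigenvalue of $M$ on $\Lambda^j\C^r$ is simple. For large $n$, an arbitrarily thin cone field around its eigenline is invariant under the backward flow. Solutions in this cone give equality for $\omega_j$ along $\gamma'$. Let $\delta\to0$ and use the Lipschitz bound in \eqref{eq:size} to obtain it along $\gamma$.

Between consecutive indices of this kind, $\omega_j$ of the right hand side of \eqref{eq:upper} is affine in $j$, while $\omega_j$ of the left hand side is concave. So equality holds for all $j$.
\end{proof}

\subsection{Flat pieces}

\begin{prop}\label{prop:flat}
For each $a\in B(X)$ there is a finite cover of $X$ by compact, simply connected, subanalytic sets $U$, with continuous primitives $\phi_i^U$ of the forms $2\re\lambda_i$ having sum zero, such that the following holds. For every sequence with limit $a$ there are flat unimodular frames $(e_i)$ on $U$, depending on $n$, with
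\[
\sup_{z\in U}d\bigl(h_n(z),k_n^U(z)\bigr)=o(t_n).
\]
Here $k_n^U(z)$ is the metric for which the $e_i$ are orthogonal with norms $\exp(-t_n\phi_i^U(z))$.
\end{prop}

\begin{proof}
\textbf{Step 1.} We find a cover such that, for each $U$, there are points $z_0$, $z_1$ and a labelling of the roots with the following property: a dense set of points of $U$ lie on paths from $z_0$ to $z_1$ which are noncritical for this labelling. The initial point $z_0$ is allowed to lie in $Z_a$.

Near a point outside $Z_a$, take a short noncritical segment through it, with endpoints $z_0$ and $z_1$. Let $U$ be a much smaller closed disk about the point.

Now let $z_0\in Z_a$. The roots are holomorphic in a ramified coordinate $\varrho e^{i\theta}$ at $z_0$. Consider the nonzero functions $f=\re\int_{z_0}(\lambda_i-\lambda_j)$. Each has the form $\varrho^{\mu}f_1(\varrho,\theta)$, where $\mu\geq1$, $f_1$ is analytic, and $f_1(0,\cdot)$ has simple zeros. Their zero sets are therefore analytic arcs $\theta=\theta(\varrho)$, which for small $\varrho$ are equal or disjoint. Add radial arcs so that the complementary sectors embed in $X$.

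Parametrize the sector between consecutive arcs by $\theta=\theta_-(\varrho)+s\,\delta(\varrho)$, $0\leq s\leq1$. Factoring out the two neighboring zero arcs of $f$, we have
\[
|f|=\varrho^\mu\,\bigl(\delta_-+s\delta\bigr)\bigl(\delta_++(1-s)\delta\bigr)\,f_2(\varrho,s).
\]
Here $\delta_\pm$ and $\delta$ are nonnegative analytic functions of $\varrho$, and $f_2$ is positive and analytic up to $\varrho=0$. Such functions of $\varrho$ satisfy $\delta'\geq-C\delta$ near $0$. Hence, for small $\varrho$ and $0<s<1$,
\[
\varrho\,\partial_\varrho\log|f|\geq\tfrac12,\qquad
\partial_s\log|f|\geq-C\ \ (s\leq\tfrac12),\qquad
\partial_s\log|f|\leq C\ \ (s\geq\tfrac12).
\]
So every $|f|$ increases along a path which leaves $z_0$ with $s$ constant, moves $s$ to $\frac12$ slowly compared with $\log\varrho$, and continues along $s=\frac12$. Take $z_1$ on $s=\frac12$, and let $U$ be the closed sector of much smaller radius. Finitely many of these sectors cover a neighborhood of $z_0$.

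\smallskip
\textbf{Step 2.} Normalize $\phi=\phi^U$ by $\phi(z_0)=0$. By Lemma \ref{lem:wkb} and the Lipschitz bound, uniformly for $z\in U$,
\[
\vec d\bigl(h_n(z_0),h_n(z)\bigr)=t_n\phi(z)+o(t_n),\qquad
\vec d\bigl(h_n(z),h_n(z_1)\bigr)=t_n\bigl(\phi(z_1)-\phi(z)\bigr)+o(t_n).
\]
The first formula also holds for $z=z_1$. Choose a flat frame which is orthonormal at $z_0$ and orthogonal at $z_1$, with increasing norms there.

Put $w=e_1\wedge\dots\wedge e_j$ and $w'=e_{j+1}\wedge\dots\wedge e_r$. Between $z_0$ and $z_1$, the vector $w$ decays as fast as the two displayed distances permit, up to $e^{o(t_n)}$. Hence it does so on each of the two legs. Likewise $w'$ grows as fast as permitted. Therefore
\[
\log|w|_{h_n(z)}=-t_n\sum_{i\leq j}\phi_i(z)+o(t_n),\qquad
\log|w'|_{h_n(z)}=-t_n\sum_{i>j}\phi_i(z)+o(t_n).
\]
The projection onto $\langle e_1,\dots,e_j\rangle$ along the other $e_i$ has norm at most $|w||w'|/|w\wedge w'|=e^{o(t_n)}$. This holds for every $j$, and the proposition follows.
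\end{proof}

\subsection{Comparison of energies}
By a \textbf{graph} in a surface we mean a finite graph with a map to the surface which is piecewise analytic on the edges.

\begin{definition}
A sequence $(\rho_n,t_n)$ is \textbf{$a$-bounded} on a graph in $X$, or in a finite cover of $X$, if there are metrics $k_n$ on the fibers over the vertices such that
\[
t_n^{-1}\vec d\bigl(k_n(\gamma(0)),k_n(\gamma(1))\bigr)\preceq\int_\gamma v_a+o(1)
\]
for every oriented edge $\gamma$. The two fibers are compared by flat transport along $\gamma$.
\end{definition}

By \eqref{eq:upper}, a sequence with limit $a$ is $a$-bounded on every graph. For a connected surface $S$, let $\Loc(S)$ be its $\PGL(r,\C)$ character variety.

\begin{lem}\label{lem:KN}
For a graph in $S$ there are finitely many nonzero regular functions $f_i$ on $\Loc(S)$, defined over $\Q$, and real numbers $c_i(a)$, with the following property. A sequence is $a$-bounded on the graph if and only if $\limsup t_n^{-1}\log|f_i(\rho_n)|\leq c_i(a)$ for all $i$.
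\end{lem}

\begin{proof}
The group $G$ of projective changes of frame at the vertices acts on $\bigoplus_{\gamma,j}\mathrm{End}\bigl((\Lambda^j\C^r)^{\otimes r}\bigr)$. Let $\mathbf v_n$ be the vector whose $(\gamma,j)$ component is the transport from $\gamma(1)$ to $\gamma(0)$, multiplied by $\exp\bigl(-rt_n\,\omega_j(\int_\gamma v_a)\bigr)$. The sequence is $a$-bounded exactly when $\inf_{g\in G}\|g\mathbf v_n\|\leq e^{o(t_n)}$.

Choose multihomogeneous generators $I_i$ of the ring of invariants, defined over $\Q$. By the Kempf--Ness theorem \cite{KN}, they have no common zero on the compact set of unit minimal vectors. Hence
\[
\inf_{g\in G}\|g\mathbf v\|\asymp\max_i|I_i(\mathbf v)|^{1/\deg I_i}.
\]
Finally, $I_i(\mathbf v_n)=e^{-c_i(a)t_n}f_i(\rho_n)$ for a regular function $f_i$. We discard those $f_i$ which vanish identically.
\end{proof}

\begin{prop}\label{prop:energy}
Let $(\rho_n,t_n)$ have limit $b$. Suppose that either
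\begin{enumerate}
\item[(a)] it is $a$-bounded on every graph in $X$; or
\item[(b)] the $\rho_n$ are Hitchin, and it is $a$-bounded on every graph in each of the surfaces $S_m$ of \S\ref{sec:BD}.
\end{enumerate}
Then $E_\infty(b)\leq E_\infty(a)$, with equality only if $b=a$.
\end{prop}

\begin{proof}
\textbf{Step 1.} We build a competitor for $h_n$. Choose a holomorphic coordinate on each face of a fixed triangulation of $X$. For small $\delta$, decompose $X$ into coordinate squares of side $\delta$, and triangles of size comparable to $\delta$ and uniformly bounded shape. We arrange that the triangles have total area $O(\delta)$.

In case (a), take the metrics given by $a$-boundedness on the $1$-skeleton. Extend them over the triangles by coning, and over the squares by geodesic interpolation, first in $x$ and then in $y$. The resulting equivariant map $k_n$ is $Ct_n$-Lipschitz for large $n$. By \eqref{eq:convex}, its vector speeds on the squares satisfy
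\begin{equation}\label{eq:competitor}
t_n^{-1}dk_n(\xi)^\downarrow\preceq v_a(\xi)+\epsilon(\delta)+o(1),\qquad \xi=\partial_x,\partial_y ,
\end{equation}
where $\epsilon(\delta)$ denotes a quantity tending to $0$ with $\delta$.

In case (b), lift the decomposition to $\Sigma_m$. Call a cell exceptional if it meets the closure of $P_0$. Use the graph formed by the vertices and edges lying in $S_m$. At each of its vertices which belongs to an exceptional cell, add two noncommuting loops in $S_m$. For large $m$, these loops can be chosen in a fixed compact part of the infinite cyclic cover. By Lemma \ref{lem:proper}, at such a vertex the metric given by $a$-boundedness is within $C_\delta t_n$ of $h_n$, where $C_\delta$ is independent of $m$. Assign $h_n$ to the vertices outside $S_m$, and extend as before. Then \eqref{eq:competitor} holds on the squares that are not exceptional, and the exceptional cells carry energy at most $C_\delta t_n^2$.

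In both cases, taking $m=1$ and $C_\delta=0$ in case (a),
\[
\limsup_n t_n^{-2}E(k_n)\leq m\bigl(E_\infty(a)+\epsilon(\delta)\bigr)+C_\delta .
\]

\textbf{Step 2.} The lift of $h_n$ minimizes energy on $\Sigma_m$. Compare it with the midpoint of $h_n$ and $k_n$. By \eqref{eq:convex} and the parallelogram law,
\[
\int_{\Sigma_m}\sum_{\xi=\partial_x,\partial_y}\bigl|dk_n(\xi)^\downarrow-\Psi_n(\xi)^\downarrow\bigr|^2\,dx\,dy\leq2\bigl(E(k_n)-mE(\rho_n)\bigr).
\]
Divide by $mt_n^2$. Let $n\to\infty$, then $m\to\infty$ in case (b), and then $\delta\to0$. Lemma \ref{lem:speed} gives $E_\infty(b)\leq E_\infty(a)$.

If equality holds, the left hand side tends to zero. Then \eqref{eq:competitor} gives $v_b(\xi)\preceq v_a(\xi)$ for $\xi=\partial_x,\partial_y$. Since the energies agree, these vectors have equal norms, so they are equal. The coordinates may be rotated at will. Thus $v_b=v_a$, and $b=a$.
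\end{proof}

\subsection{Deformations of a Hitchin representation}

\begin{lem}\label{lem:ball}
Let $(\rho_n,t_n)$ be a Hitchin sequence with limit $a$. There is $C$ such that, for large $n$, there is a holomorphic family of flat connections $\nabla_n+B_n(\beta)$, parametrized by $\{\beta\in\C^N:|\beta|<t_n^{-C}\}$, with $B_n(0)=0$ and $\sup_X|B_n(\beta)|_{h_n}\leq1$. The monodromy $\rho_n(\beta)$ maps the real ball injectively to $\Hit$, and the pullback of the symplectic volume is at least a fixed multiple of Lebesgue measure.
\end{lem}

\begin{proof}
\textbf{Step 1.} By \cite{Hi2}, the Higgs bundle of $\rho_n$ is $(\mathcal E,t_n\Phi_n)$, where $\mathcal E=K_X^{(r-1)/2}\oplus\dots\oplus K_X^{(1-r)/2}$ and $\Phi_n$ converges to a stable Higgs field. Let $\mathcal F_j$ be the sum of the first $j$ summands. Then $\Phi_n$ maps $\mathcal F_j$ to $\mathcal F_{j+1}\otimes K_X$, and it induces fixed isomorphisms between the successive quotients. Let $h_0$ be the metric on $\mathcal E$ induced by the hyperbolic metric. We claim that
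\begin{equation}\label{eq:poly}
t_n^{-C}h_0\leq h_n\leq t_n^Ch_0 .
\end{equation}

We use the maximum principle as in \cite{Li}. Let $e^{u_j}$ be the ratio of the metrics induced by $h_n$ and $h_0$ on $\det\mathcal F_j$, so that $u_0=u_r=0$. Curvature decreases in holomorphic subbundles, and $\deg\mathcal F_j>0$ for $0<j<r$. So Hitchin's equation gives
\[
\Delta u_j\geq c-Ct_n^2\exp(u_{j+1}+u_{j-1}-2u_j),\qquad c>0 .
\]
Thus $2\max u_j\leq\max u_{j-1}+\max u_{j+1}+2\log t_n+C$, and hence $u_1\leq C\log t_n$. If $s$ is a local generator of $\mathcal F_1$, then $s,\Phi_ns,\dots,\Phi_n^{r-1}s$ converges to a frame, and these vectors have $h_n$-norm at most $t_n^C$. Since $\det h_n=\det h_0$, this proves \eqref{eq:poly}.

\smallskip
\textbf{Step 2.} Let $\psi$ be a traceless endomorphism of $\mathcal E$. Stability of the limit and ellipticity give $\|\bar\partial\psi\|^2+\|[\Phi_n,\psi]\|^2\geq c\|\psi\|^2$ in the metric $h_0$. In the metric $h_n$, the K\"ahler identities give $\|\nabla_n\psi\|^2=2\|\bar\partial\psi\|^2+2t_n^2\|[\Phi_n,\psi]\|^2$. By \eqref{eq:poly}, the Laplacian of $\nabla_n$ on traceless endomorphisms is at least $t_n^{-C}$. The same holds on $2$-forms, by the K\"ahler identities.

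The harmonic bundle has bounded geometry at scale $t_n^{-1}$. So the constants in the elliptic estimates, and the norm of the Green operator $\mathsf G$ on $2$-forms, are polynomial in $t_n$.

\smallskip
\textbf{Step 3.} Identify the harmonic $1$-forms with $\C^N$ by a real orthonormal basis. For $|\beta|<t_n^{-C}$ with $C$ large, the contraction principle solves Kuranishi's equation
\[
B=\beta-\nabla_n^*\,\mathsf G(B\wedge B).
\]
Then $\nabla_n+B$ is flat, depends holomorphically on $\beta$, and is real for real $\beta$. By continuity, the real members are Hitchin. After increasing $C$, both $\sup|B|$ and the derivative of $B-\beta$ in $\beta$ are smaller than any given power of $t_n^{-1}$. At $\beta=0$ the symplectic volume is the $L^2$ volume, so the bound on volume follows.

Suppose a gauge transformation relates $B$ and $B'$, and let $\psi$ be its traceless part. Since $B$ and $B'$ are coclosed, pairing the gauge equation with $\nabla_n\psi$ gives $\|\nabla_n\psi\|\leq(\sup|B|+\sup|B'|)\|\psi\|$. By Step 2, $\psi=0$. Hence $B=B'$.
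\end{proof}

\section{From shears to spectral curves}\label{sec:shear}

\subsection{Positive majorants}
Let $S$ be a cut. A regular function $f\neq0$ on $\Loc(S)$ is a Laurent polynomial in the exponentiated shears. Let $\nu_f:\R^{N_S}\to\R$ be the support function of its Newton polytope.

Let $\mathcal X$ be the moduli space of $\PGL(r,\C)$ local systems on $S$ with an invariant flag at each of the three ends. The product $W$ of three Weyl groups acts birationally on $\mathcal X$ by changing the flags. Since $S$ has positive genus and three ends, the following results apply.

\begin{itemize}
\item[(T1)] The ring $\mathcal O(\mathcal X)$ is the ring of functions which are Laurent polynomials in every cluster Poisson chart \cite{Sh}.
\item[(T2)] This ring has a basis of theta functions $\vartheta_q$, which have nonnegative Laurent coefficients in every chart. The group $W$ acts by cluster transformations and permutes this basis \cite{GHKK,GS}.
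\item[(T3)] Theta functions are valuatively independent \cite{CMMM}. That is, the Newton polytope of a finite sum $\sum c_q\vartheta_q$ is the convex hull of the Newton polytopes of the $\vartheta_q$ with $c_q\neq0$.
\end{itemize}

\begin{lem}\label{lem:majorant}
For every regular function $f\neq0$ on $\Loc(S)$ there is a regular function $f^+$ on $\Loc(S)$ with nonnegative Laurent coefficients and the same Newton polytope. On $\Hit$ we then have $|f|\leq Cf^+$ and $\log f^+=\nu_f(\sigma^S)+O(1)$.
\end{lem}

\begin{proof}
Write $f=\sum c_q\vartheta_q$, and put $f^+=\sum|c_q|\vartheta_q$. It has the same Newton polytope by (T3), and it is $W$-invariant by (T2). The map which forgets the flags is proper over the smooth variety $\mathrm{Hom}(\pi_1S,\PGL(r,\C))$, and is generically a Galois cover with group $W$. So $f^+$ descends to a rational function which is integral over the regular functions. It is therefore regular. The two estimates follow by comparing each monomial with those at the vertices of the polytope.
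\end{proof}

\subsection{Absence of folding}
The next proposition plays the role that the criterion on bending plays in \cite{OSWW}.

\begin{prop}\label{prop:nofold}
Let $(\rho_n,t_n)$ be a Hitchin sequence with limit $a$, and let $S$ be a cut for which $t_n^{-1}\sigma^S(\rho_n)\to\sigma_0$. Then every Hitchin sequence $(\rho_n',t_n')$ with $\sigma^S(\rho_n')/t_n'\to\sigma_0$ is $a$-bounded on every graph in $S$.
\end{prop}

\begin{proof}
We may assume $\Sigma'=\Sigma$. Let $f=f_i$ be one of the functions of Lemma \ref{lem:KN}. By Lemma \ref{lem:majorant}, it suffices to prove
\begin{equation}\label{eq:goal}
\nu_f(\sigma_0)=\lim t_n^{-1}\log f^+(\rho_n)\leq c_i(a).
\end{equation}
We find a small deformation of $\rho_n$ at which $f^+$ has not decreased much and $|f|$ is nearly as large as $f^+$. Fix $\eta>0$.

\smallskip
\textbf{Step 1.} By \eqref{eq:growth}, the real family of Lemma \ref{lem:ball} lies in the region $|\sigma|\leq Ct_n$ of $\V$. Let $\mathcal Z_n$ be the part of this region where $|f|<e^{-\eta t_n}f^+$.

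Translate a unit cube in $\R^{N_S}$ to the origin, and divide $f$ by its largest coefficient. The resulting functions lie in a compact family of nonzero Laurent polynomials of bounded degree. By the sublevel estimate for polynomials, there is $\kappa>0$, depending only on $f$, such that the set $\{|f|<\delta f^+\}$ has measure at most $C\delta^\kappa$ in each unit cube. By (B1) and (B2), the symplectic volume of $\mathcal Z_n$ is therefore at most $Ct_n^Ne^{-\kappa\eta t_n}$.

\smallskip
\textbf{Step 2.} Choose $0<\epsilon<\kappa\eta/N$. The function $\beta\mapsto f^+(\rho_n(\beta))$ is holomorphic and bounded by $e^{C_1t_n}$ on the complex ball of radius $t_n^{-C}$. At $\beta=0$ it is at least $e^{-C_1t_n}$. On the ball of radius $e^{-\epsilon t_n}$, it differs from its Taylor polynomial of the fixed degree $\lceil4C_1/\epsilon\rceil$ by at most $e^{-2C_1t_n}$.

By compactness, there is $c>0$ such that every polynomial $Q$ of this degree satisfies $|Q|\geq2c|Q(0)|$ on at least half of any real ball centered at $0$. Hence
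\[
f^+(\rho_n(\beta))\geq cf^+(\rho_n)
\]
on half of the real ball of radius $e^{-\epsilon t_n}$. By Lemma \ref{lem:ball}, the image of this set in $\Hit$ has volume at least $c'e^{-N\epsilon t_n}$. For large $n$, it therefore contains a point $\rho_n(\beta_n)$ outside $\mathcal Z_n$.

\smallskip
\textbf{Step 3.} Since $|B_n(\beta_n)|_{h_n}\leq1$, the metrics $h_n$ show that $(\rho_n(\beta_n),t_n)$ is $a$-bounded on every graph. Lemma \ref{lem:KN} now gives
\[
cf^+(\rho_n)\leq e^{\eta t_n}\,|f(\rho_n(\beta_n))|\leq\exp\bigl(t_n(c_i(a)+\eta+o(1))\bigr).
\]
Letting $\eta\to0$ proves \eqref{eq:goal}.
\end{proof}

For the rest of \S\ref{sec:shear} and in \S\ref{sec:convex}, fix a cut with $\Sigma'=\Sigma$.

\begin{thm}\label{thm:determine}
Let $(\rho_n,t_n)$ and $(\rho_n',t_n')$ be Hitchin sequences with limits $a$ and $b$. Suppose that, for every $m$, the vectors $\sigma^{S_m}(\rho_n)/t_n$ and $\sigma^{S_m}(\rho_n')/t_n'$ converge to the same limit. Then $a=b$.
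\end{thm}

\begin{proof}
Propositions \ref{prop:nofold} and \ref{prop:energy}(b) give $E_\infty(b)\leq E_\infty(a)$. By symmetry equality holds, and so $b=a$.
\end{proof}

\subsection{Crossing the closed leaves}
We now reduce the hypothesis of Theorem \ref{thm:determine} to finitely many coordinates. A \emph{monomial} will mean the exponential of a rational linear form on $\V$.

\begin{lem}\label{lem:glue}\hfill
\begin{enumerate}
\item[(i)] Each exponentiated shear of $S_m$ is a subtraction-free rational expression in monomials and in the quantities $e^{p_\alpha}=e^{\ell_\alpha}-1$.
\item[(ii)] In a suitable basis, each entry of each $\rho(\gamma)$ is a linear combination of monomials divided by a product of factors $\prod_{\alpha\in A}e^{\ell_\alpha}-1$, where the $A$ are nonempty sets of indices.
\end{enumerate}
\end{lem}

\begin{proof}
Every vertex of the lifted triangulation of $S_m$ is a vertex of $\widetilde\Lambda$. Given finitely many such vertices, choose triangles of $\widetilde\Lambda$ containing them, and add all triangles which separate two of these. This collection is finite except near finitely many lifts of closed leaves. At such a lift, with attracting endpoint $o$, it contains two infinite fans with apex $o$. Remove the tails of these fans, beyond edges $(o,q)$ and $(o,q')$, and insert the single triangle $(o,q,q')$. We obtain a triangulated polygon containing the given vertices.

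Changes of triangulation of a polygon are subtraction-free \cite{FG}. So for (i) it suffices to treat the triple ratios of $(o,q,q')$ and the double ratios along $(o,q)$ and $(o,q')$.

Take $F(o)$ and $F(q)$ to be the standard and opposite flags. By \cite[\S9]{FG}, crossing a triangle of the fan is effected by a totally positive upper unipotent matrix, whose minors are nonnegative combinations of monomials. The holonomy of the closed leaf, in the direction that moves $q$ into the tail, is $uT$. Here $u$ is the product of these matrices over one period. The matrix $T$ is diagonal, and the ratios $T_i/T_{i+1}$ are among the $e^{-\ell_\alpha}$. Crossing the whole tail is effected by
\[
u_\infty=u\,(TuT^{-1})(T^2uT^{-2})\cdots=uTu_\infty T^{-1}.
\]
On $\Lambda^j\R^r$, with its standard basis indexed by subsets, this says that for $I<J$
\begin{equation}\label{eq:recursion}
(1-T_I/T_J)\,(u_\infty)_{IJ}=\sum_{I<K\leq J}u_{IK}\,(T_K/T_J)\,(u_\infty)_{KJ}.
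\end{equation}
Now $T_J/T_I$ is a nonempty product of factors $1+e^{p_\alpha}$. Thus $T_J/T_I-1$ is a polynomial in the $e^{p_\alpha}$ with nonnegative coefficients. By induction, the minors of $u_\infty$ are subtraction-free.

The same argument applies to the matrix $u'_\infty$ for the other tail. After slithering, the gluing parameters enter it through conjugation by a diagonal matrix of monomials. We have $F(q')=u_\infty u_\infty'F(q)$. The triple and double ratios in question are ratios of products of minors of $u_\infty u'_\infty$ and of the matrices for the two adjacent triangles. This proves (i).

For (ii), compute $\rho(\gamma)$ along a path in such a polygon. It is a product of matrices $(u_\infty u_\infty')^{\pm1}$ and of the edge and triangle matrices of \cite[\S9]{FG}. The latter have Laurent polynomial entries and monomial determinants. Now use \eqref{eq:recursion} with $j=1$.
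\end{proof}

\begin{prop}\label{prop:H}
There is a continuous map $\Hs_\infty:\R^N\to B(X)$ such that every Hitchin sequence with $t_n^{-1}p(\rho_n)\to p$ has limit $\Hs_\infty(p)$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:glue}(ii), $|\rho_n|=O(t_n)$, so subsequences have limits. By Lemma \ref{lem:glue}(i), $t_n^{-1}\sigma^{S_m}(\rho_n)$ converges to a piecewise linear function of $p$. By Theorem \ref{thm:determine}, all the subsequential limits agree and depend only on $p$. Continuity follows by a diagonal argument.
\end{proof}

\section{From spectral curves to shears}\label{sec:convex}

\subsection{A polyhedral set}
A polyhedron is called rational if it is defined by inequalities with rational linear parts. The constant terms are arbitrary.

\begin{lem}\label{lem:polyhedral}
For each $a\in B(X)$ there is a finite union $\mathcal P\subset\R^N$ of rational polyhedra such that $\Hs_\infty^{-1}(a)\subset\mathcal P$, and $E_\infty\circ\Hs_\infty\leq E_\infty(a)$ on $\mathcal P$.
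\end{lem}

\begin{proof}
Lift the cover of Proposition \ref{prop:flat} to $\widetilde X$. Consider equivariant choices of a flat unimodular frame on each lifted set. If $U$ meets $U'$, write $e_j^{U'}=\sum_ig_{ij}^{UU'}e_i^U$, and put
\[
\tau_{ij}^{UU'}=\min_{U\cap U'}\bigl(\phi_i^U-\phi_j^{U'}\bigr).
\]
There are finitely many ordered pairs $(U,U')$ modulo $\pi_1$. The model metrics $k_n^U$ agree to $o(t_n)$ on all overlaps if and only if
\begin{equation}\label{eq:transition}
|g_{ij}^{UU'}|\leq\exp\bigl(t_n(\tau_{ij}^{UU'}+o(1))\bigr)\qquad\text{for all }U,U',i,j .
\end{equation}

Let $\mathcal D$ be the set of pairs $(e^{p(\rho)},R)$, with $\rho$ Hitchin and $R=(R_{ij}^{UU'})$ positive, for which some choice of frames satisfies $|g_{ij}^{UU'}|\leq R_{ij}^{UU'}$. This set is semialgebraic. Let $\mathcal P$ be the set of $p$ such that $(p,\tau)$ is a limit as in (S2). Then $\mathcal P$ is a finite union of rational polyhedra. It contains $\Hs_\infty^{-1}(a)$, by Proposition \ref{prop:flat}.

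If $p\in\mathcal P$, there is a Hitchin sequence with limit $\Hs_\infty(p)$ and with frames satisfying \eqref{eq:transition}. Each model metric has vector speed exactly $t_nv_a$. An edge of a graph splits into finitely many arcs, each lying in one set $U$. By the triangle inequality, the sequence is $a$-bounded on every graph in $X$. Now apply Proposition \ref{prop:energy}(a).
\end{proof}

\subsection{Strict convexity}
The following is a form of Alexandrov's theorem \cite{Al}.

\begin{lem}\label{lem:alexandrov}
Let $\varphi$ be a convex function near $0\in\R^2$, and let $c>0$. Suppose that $\kappa\varphi_{11}+\kappa^{-1}\varphi_{22}\geq c$ as distributions, for all $\kappa>0$. Then $\varphi(\cdot,0)$ does not have a local maximum at $0$.
\end{lem}

\begin{proof}
Otherwise $\varphi(\cdot,0)$ is constant near $0$. Subtract an affine function of $s_2$ so that $\varphi(s_1,0)=0$, $\varphi\geq0$, and $\varphi(0,s_2)=o(s_2)$ as $s_2\downarrow0$. Then
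\[
0\leq\varphi(s_1,s_2)\leq\tfrac12\varphi(2s_1,0)+\tfrac12\varphi(0,2s_2)=o(s_2)
\]
uniformly for small $s_1$. Take $\kappa=1/\epsilon$, and test the inequality against $\chi_1(s_1)\chi_2(s_2/\epsilon)$. Here the $\chi_i\geq0$ are fixed bump functions, with $\chi_1$ supported near $0$ and $\chi_2$ supported in $(0,1)$. The left hand side is $o(\epsilon)$, while the right hand side is a positive multiple of $\epsilon$.
\end{proof}

\begin{prop}\label{prop:finite}
Let $a\in B(X)$, and let $l$ be a linear form on $\V$.
\begin{enumerate}
\item[(i)] If $l$ is a coordinate of $\sigma^S$, then $l\circ\bar\sigma$ takes finitely many values on $\Hs_\infty^{-1}(a)$.
\item[(ii)] For any $l$, it takes finitely many values on the part of $\Hs_\infty^{-1}(a)$ where all $p_\alpha>0$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1.} Divide $\mathcal P$ into finitely many relatively open rational polyhedra, on each of which every $p_\alpha$ and every $p_\alpha-p_{\alpha'}$ is positive, negative or zero throughout. Suppose the conclusion fails. Then one of these polyhedra, $\mathcal Q$, contains a point $p^0\in\Hs_\infty^{-1}(a)$, and $l\circ\bar\sigma$ is not constant on $\mathcal Q$. In case (ii), all $p_\alpha>0$ on $\mathcal Q$. Choose a rational vector $\xi_1$ tangent to $\mathcal Q$ such that the derivative $\dot\sigma_1$ of $\bar\sigma$ along $\xi_1$ satisfies $l(\dot\sigma_1)\neq0$.

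In case (i), the Hamiltonian flow of $\ell_\alpha$ is a twist along a curve of $\partial P$ \cite{Go}, so it preserves $l$. Hence the Hamiltonian vector of $l$ lies in the rational subspace $\bigcap_\alpha\ker\ell_\alpha$. This subspace therefore contains a rational vector $\dot\sigma_2$ with
\begin{equation}\label{eq:pair}
\Omega(\dot\sigma_1,\dot\sigma_2)\neq0 .
\end{equation}
Let $\xi_2\in\R^N$ have vanishing $p_\alpha$ components, and the same other components as $\dot\sigma_2$. In case (ii), take any rational $\dot\sigma_2$ satisfying \eqref{eq:pair}, and let $\xi_2$ correspond to it under the linear isomorphism $\bar\sigma$ near $p^0$. Put
\[
\varphi(s_1,s_2)=E_\infty\bigl(\Hs_\infty(p^0+s_1\xi_1+s_2\xi_2)\bigr).
\]
This function is continuous. By Lemma \ref{lem:polyhedral}, $\varphi(\cdot,0)$ has a local maximum at $0$. We shall contradict Lemma \ref{lem:alexandrov}.

\smallskip
\textbf{Step 2.} We complexify this plane. Fix a small $\delta>0$ and a sequence $t_n\to\infty$. For $w\in\C^2$ with $|\re w_j|<\delta t_n$, set
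\[
p=t_np^0+w_1\xi_1+w_2\xi_2 .
\]
By the choice of $\mathcal Q$, each $e^{p_\alpha}$ is exponentially large, exponentially small, or identically $1$ on this tube. So $\ell_\alpha=\log(1+e^{p_\alpha})$ extends holomorphically from the real points.

Among the small $e^{p_\alpha}$, any two are identically equal or have exponentially different sizes. Hence the denominators $\prod_{\alpha\in A}(1+e^{p_\alpha})-1$ of Lemma \ref{lem:glue}(ii) have modulus at least $e^{-Ct_n}$. That lemma thus gives a holomorphic family of representations $\rho_n(w)$, with entries bounded by $e^{Ct_n}$, which is Hitchin for real $w$. Since the $\xi_j$ are rational, the family has period $2\pi iq$ in each variable, for a fixed integer $q$. By (B2) and analytic continuation,
\[
\Omega(\partial_{w_1},\partial_{w_2})=\Omega(\dot\sigma_1,\dot\sigma_2)+o(1)
\]
uniformly.

The representations are irreducible outside a proper analytic subset. On that subset we define $E$ by semisimplification. By \eqref{eq:size}, $E\leq Ct_n^2$ on the tube. So $E$ agrees almost everywhere with a plurisubharmonic function, and \eqref{eq:hk} holds as distributions on the whole tube.

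Let $\varphi_n(s)$ be the average of $t_n^{-2}E(\rho_n(w))$ over the torus $\re w=t_ns$. The functions $\varphi_n$ are convex and uniformly bounded. By \eqref{eq:pair}, there is $c>0$ such that for large $n$
\begin{equation}\label{eq:MA}
\kappa(\varphi_n)_{11}+\kappa^{-1}(\varphi_n)_{22}\geq c\qquad\text{for all }\kappa>0 .
\end{equation}

\smallskip
\textbf{Step 3.} We show that, along a subsequence, $\varphi_n\to\varphi$ almost everywhere near $0$. Let $f$ be a regular function on $\Loc(\Sigma)$ defined over $\Q$, and expand
\[
f(\rho_n(w))=\sum_{k\in\mathbb Z^2}c_{n,k}\,e^{k\cdot w/q}.
\]
Cauchy's estimate gives $|c_{n,k}|\leq\exp\bigl(t_n(C-\delta|k|/q)\bigr)$. There are countably many pairs $(f,k)$, so we may assume that each $t_n^{-1}\log|c_{n,k}|$ has a limit $b_k\in[-\infty,\infty)$.

Let $|s|<\delta/2$ lie outside a suitable countable union of lines. Then for every $f$, either all $b_k=-\infty$, or $b_k+k\cdot s/q$ attains its maximum at a single $k$. In both cases $t_n^{-1}\log|f(\rho_n(w))|$ tends to a constant in $[-\infty,\infty)$, uniformly on the torus $\re w=t_ns$.

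Take any points $w_n$ on these tori, and let $b$ be the limit of a subsequence of the semisimplified $(\rho_n(w_n),t_n)$. The Hitchin sequence $(\rho_n(t_ns),t_n)$ has limit $b'=\Hs_\infty(p^0+s_1\xi_1+s_2\xi_2)$. Every $f$ grows at the same rate along the two sequences. By Lemma \ref{lem:KN}, the first is $b'$-bounded and the second is $b$-bounded, on every graph in $X$. Proposition \ref{prop:energy}(a) gives $E_\infty(b)=E_\infty(b')=\varphi(s)$. By Lemma \ref{lem:speed}, $t_n^{-2}E\to\varphi(s)$ uniformly on the tori. Hence $\varphi_n(s)\to\varphi(s)$.

Thus $\varphi$ is convex and satisfies \eqref{eq:MA}. This contradicts Lemma \ref{lem:alexandrov}.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of the Main Theorem}
Pulling back to a finite cover preserves Hitchin representations and harmonic metrics, and it is injective on $B(X)$. We may therefore pass to covers freely.

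\subsubsection{Convergence of shears}
We may assume that the cut has $\Sigma'=\Sigma$. Let $l$ be a coordinate of $\sigma^S$, and put
\[
l(t,a)=t^{-1}\,l\bigl(\sigma(\rho_X(t\cdot a))\bigr).
\]
This function is continuous. By \eqref{eq:size} and \eqref{eq:growth}, it is bounded for $t\geq1$ and $a$ in a bounded set.

Suppose that it has different limits $l_0<l_1$ along two sequences $(t_n,a_n)$ and $(t_n',a_n')$ tending to $(\infty,a)$. Let $l_0<l_*<l_1$. For large $n$, the segment joining $(t_n,a_n)$ to $(t_n',a_n')$ contains a point at which the value is $l_*$. These points form a Hitchin sequence with limit $a$. By \eqref{eq:growth}, its rescaled coordinates subconverge to some $p\in\R^N$. Then $\Hs_\infty(p)=a$ by Proposition \ref{prop:H}, and $l(\bar\sigma(p))=l_*$. Since $l_*$ was arbitrary, this contradicts Proposition \ref{prop:finite}(i).

So $l(t,a')$ has a limit as $(t,a')\to(\infty,a)$, for every $a$. This means that $l(t,\cdot)$ converges locally uniformly to a continuous function.

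\subsubsection{Convergence of lengths}
Let $\gamma\neq1$. We may assume that it is primitive. By Scott's theorem \cite{Sc}, it lifts to a simple closed curve in a finite cover. After a further cover, the lift is nonseparating and the genus is at least $3$. The lift is then a curve of $\partial P$ for some cut. By (B1), $L(\rho(\gamma))$ is a linear function of $\sigma^S(\rho)$. This completes the proof of (i).

\subsubsection{Invariance}
Part (ii) follows from (i) and Theorem \ref{thm:determine}.

For (iii), take a Hitchin sequence $(\rho_n,t_n)$ with limit $a\in B(X)$. By \eqref{eq:size}, $t_n^{-1}\cdot\Hs_Y(\rho_n)$ is bounded. By (i), applied to both $X$ and $Y$, every limit point $b\in B(Y)$ has the same limiting shears as $a$, for all cuts. By (ii) for $Y$, the point $b=\tau_{XY}(a)$ depends only on $a$.

The map $\tau_{XY}$ commutes with scaling, and it is continuous by a diagonal argument. Its inverse is $\tau_{YX}$. Thus $\rho_n\to[a]$ in $\overline{\Hit}{}^X$ if and only if $\rho_n\to[\tau_{XY}(a)]$ in $\overline{\Hit}{}^Y$, and the identity extends to a homeomorphism.

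Finally, a mapping class $\psi$ induces a homeomorphism $\overline{\Hit}{}^X\to\overline{\Hit}{}^{\psi X}$. Composing it with the identification just constructed gives the action. \qed

\subsection{Proof of Corollary \ref{cor:parreau}}
Traces generate the coordinate ring of the $\SL(r,\C)$ character variety. By the Kempf--Ness estimate used in Lemma \ref{lem:KN}, there is therefore a finite set of elements $\gamma$ such that
\[
|\rho|\leq C\bigl(1+\max_\gamma|L(\rho(\gamma))|\bigr).
\]
If $a\neq0$, then $|\rho_X(t\cdot a)|\asymp t$ by \eqref{eq:size}. So some $L^\gamma_\infty(a)$ is nonzero. By part (i) of the Main Theorem, sending $[a]$ to the projective class of $(L_\infty^\gamma(a))_\gamma$ extends the identity continuously. The extension is surjective because its image is compact and dense. It is equivariant because it is so on $\Hit$. \qed

\subsection{Proof of Corollary \ref{cor:chart}}
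By part (i) of the Main Theorem, $\Hs_\infty^{-1}(\mathcal U)$ is the set on which all $p_\alpha>0$. The map $\bar\sigma$ identifies this set with $\mathcal C$. For $a\in\mathcal U$, repeat the proof of convergence of shears with an arbitrary linear form $l$, using Proposition \ref{prop:finite}(ii). It shows that $t^{-1}\sigma(\rho_X(t\cdot a))$ converges locally uniformly on $\mathcal U$ to a continuous map $\mathcal U\to\mathcal C$. By Proposition \ref{prop:H}, its inverse is the continuous map $\Hs_\infty\circ\bar\sigma^{-1}$. \qed

\end{document}
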